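\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}

\newcommand{\bN}{\mathbf{N}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Inv}{Inv}

\title[Unique ergodicity and the generic point property]{Uniquely ergodic Polish groups have the generic point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
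We show that the universal minimal flow $M(G)$ of a uniquely ergodic Polish group $G$ has a comeagre orbit, and that it becomes metrizable after removing an invariant set which is both meagre and null. The same holds for any amenable Polish group with fewer than $2^{\fc}$ invariant measures on $M(G)$. When $G$ is locally SIN, the exceptional set is empty; we leave open whether it is always empty.
\end{abstract}

\maketitle

\section{Introduction}

A topological group is \emph{uniquely ergodic} if each of its minimal flows carries exactly one invariant probability measure. Compact groups and extremely amenable groups have this property for obvious reasons. Glasner and Weiss~\cite{GW} showed that the infinite symmetric group has it as well, and Angel, Kechris, and Lyons~\cite{AKL} found many more examples among automorphism groups of homogeneous structures.

These examples are all obtained in two steps. First, a Ramsey theorem provides a large extremely amenable subgroup of $G$, and with it a description of the universal minimal flow $M(G)$, as in Kechris, Pestov, and Todorcevic~\cite{KPT}. Then one studies the measures on this explicit space. In each case $M(G)$ is metrizable and $G$ has the \emph{generic point property}, meaning that $M(G)$ has a comeagre orbit. The definition of unique ergodicity, however, mentions neither subgroups nor countability conditions, and one may ask whether it forces $M(G)$ to be small in either of these two senses. The question about metrizability (see Jahel and Zucker~\cite{JZ}) is the converse of the unique ergodicity problem of \cite{AKL}. The only general results in this direction that we know of concern locally compact groups: a uniquely ergodic countable group is finite (Weiss~\cite{Weiss}), and a uniquely ergodic, locally compact Polish group is compact (Jahel and Zucker; see \cite{Jahel}).

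We settle the question about the generic point property for all Polish groups. It follows that the Ramsey theorem in the first step above is a consequence of unique ergodicity.

\begin{thm}\label{t:generic}
Every uniquely ergodic Polish group $G$ has the generic point property. Consequently, $M(G)$ is the Samuel compactification of $G/H$ for some closed, extremely amenable subgroup $H \leq G$.
\end{thm}

Uniqueness of the measure is much more than the proof needs. Write $\Inv(G)$ for the compact convex set of invariant probability measures on $M(G)$, and $Z(G)$ for the set of points of $M(G)$ that have a countable basis of neighbourhoods. Our main result is as follows.

\begin{thm}\label{t:main}
For an amenable Polish group $G$, the following are equivalent:
\begin{enumerate}
\item\label{i:metr} $\Inv(G)$ is metrizable;
\item\label{i:beta} $\Inv(G)$ contains no homeomorphic copy of $\beta\bN$;
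\item\label{i:conull} $\mu(Z(G)) = 1$ for every $\mu \in \Inv(G)$.
\end{enumerate}
When they hold, $Z(G)$ is an invariant, dense $G_\delta$ subset of $M(G)$, it is a Polish space, and it contains an orbit which is comeagre in $M(G)$.
\end{thm}

In particular, an amenable Polish group without the generic point property has at least $2^{\fc}$ invariant measures on its universal minimal flow, where $\fc = 2^{\aleph_0}$. In \ref{i:conull}, one cannot replace $Z(G)$ by the comeagre orbit: Zucker~\cite{Z14} showed that this orbit is null for the infinite general linear group over a finite field, which is uniquely ergodic.

Theorem~\ref{t:main} answers the question about metrizability up to a set that is negligible for both measure and category. We remove this set for the locally SIN groups, a class that contains the abelian groups, the locally compact groups and the Banach--Lie groups.

\begin{thm}\label{t:locsin}
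Let $G$ be an amenable, locally SIN Polish group. If $\Inv(G)$ contains no copy of $\beta\bN$, and in particular if $G$ is uniquely ergodic, then $M(G)$ is metrizable.
\end{thm}

For arbitrary Polish groups we do not obtain metrizability. It does not follow formally from Theorem~\ref{t:generic}, because Kwiatkowska~\cite{Kw} has constructed Polish groups with the generic point property and a non-metrizable universal minimal flow. What remains of the problem is the following.

\begin{qst}
Is $Z(G) = M(G)$ for every uniquely ergodic Polish group $G$?
\end{qst}

Our method comes from the work of Ben Yaacov, Melleray, and Tsankov~\cite{BMT}, who deduced the generic point property from the metrizability of $M(G)$, extending a theorem of Zucker~\cite{Z16} (see also the notes \cite{Mel}). They equip $M(G)$ with a lower semicontinuous metric $\partial$ and prove that convergent sequences of points converge for $\partial$. Our hypothesis supplies no convergent sequences of points, but it does supply convergent sequences of \emph{measures}, namely the ergodic averages along orbits. We prove a version of their theorem for measures. It implies that all orbits spend most of their time $\partial$-close to one finite set, and a category argument then produces open sets of small diameter.

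The version for measures has classical antecedents. For a discrete space it belongs to the circle of results around Grothendieck's theorem on $\ell^\infty$~\cite{Gro}, and our proof uses Rosenthal's lemma~\cite{Ros}. For measures carried by a metric space itself, rather than by its compactification, closely related theorems are due to Pachl~\cite{Pachl}. The use of ultrafilters to produce many invariant means goes back to Chou~\cite{Chou}, and the passage from pointwise to uniform ergodic theorems on spaces like $\ell^\infty$ to Lotz~\cite{Lotz}.

Here are the remaining definitions. A \emph{flow} of $G$ is a compact Hausdorff space on which $G$ acts continuously. It is \emph{minimal} if it has no proper, non-empty, closed, invariant subset, and $M(G)$ is the minimal flow of which all others are factors. Measures on compact spaces are Radon, and spaces of measures carry the weak$^*$ topology. The group $G$ is \emph{amenable} if $\Inv(G) \neq \varnothing$. It is \emph{locally SIN} if there is a neighbourhood $V$ of $1_G$ such that, for every neighbourhood $O$ of $1_G$, the set $\bigcap_{v \in V} v^{-1}Ov$ is again a neighbourhood of $1_G$. It is \emph{SIN} if one can take $V = G$.

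Section~\ref{s:measures} deals with measures on the Samuel compactification of a metric space and involves no group. Section~\ref{s:proof} contains the proofs of the three theorems, followed by some applications.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Sequences of measures on the Samuel compactification of a metric space}\label{s:measures}

Let $(X,d)$ be a metric space with $d \leq 1$. Its \emph{Samuel compactification} $S(X)$ is the compactification to which exactly the bounded, uniformly continuous functions extend continuously. We use the same letter for such a function and its extension, and we write $\lambda(f)$ for $\int f \, d\lambda$. Let $\Lip(X)$ be the set of $1$-Lipschitz maps $X \to [0,1]$; its linear span is dense in $C(S(X))$. For $a, b \in S(X)$, put
\[
  \partial(a,b) = \sup \{ |f(a) - f(b)| : f \in \Lip(X) \}.
\]
This is the topometric structure introduced in \cite{BY}. Unless we say otherwise, closures, interiors and limits are taken in the compact topology, while distances and diameters refer to $\partial$. The distance between two sets is the infimum of the distances between their points.

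\begin{fct}[{\cite[Section~2]{BMT}}]\label{f:BMT}
\leavevmode
\begin{enumerate}
\item\label{i:lsc} $\partial$ is a complete metric extending $d$. It is lower semicontinuous on $S(X)^2$, and its topology is finer than the compact one.
\item\label{i:open} If $U, W \subseteq S(X)$ are open and non-empty, then $\partial(U,W) = d(U \cap X, W \cap X)$.
\item\label{i:seq} If a sequence $(a_n)$ converges to $a$ in $S(X)$, then $\partial(a_n,a) \to 0$.
\end{enumerate}
\end{fct}

By lower semicontinuity, a set and its closure have the same diameter, and
\[
  B(F,\varepsilon) = \{ a \in S(X) : \partial(a,b) \leq \varepsilon \text{ for some } b \in F \}
\]
is closed whenever $F$ is finite.

The content of Fact~\ref{f:BMT}\ref{i:seq} is that a uniformly separated sequence of points cannot converge. We need to know that a sequence of measures cannot converge as soon as a fixed portion of its mass is uniformly separated.

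\begin{thm}\label{t:measures}
Let $(\lambda_n)$ be a sequence of probability measures on $S(X)$ and let $\varepsilon > 0$. Suppose that there are finite sets $K_n \subseteq S(X)$ such that
\[
  \lambda_n(K_n) \geq \varepsilon \quad \text{for all } n, \qquad \partial(K_n,K_m) > \varepsilon \quad \text{for all } n \neq m.
\]
Then the set of cluster points of $(\lambda_n)$ contains a homeomorphic copy of $\beta\bN$.
\end{thm}

The sets $K_n$ may accumulate on one another, so they need not have disjoint neighbourhoods. Two lemmas take care of this. The first separates finitely many of them, with a Lipschitz constant that does not depend on their number.

\begin{lem}\label{l:finite}
Let $K_1, \ldots, K_N$ be non-empty, finite subsets of $S(X)$ at pairwise distance $> \varepsilon$. Then there are $(4/\varepsilon)$-Lipschitz functions $f_1, \ldots, f_N \colon X \to [0,1]$ such that $f_i = 1$ on $K_i$ and $\sum_i f_i \leq 1$.
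\end{lem}

\begin{proof}
Choose a finite set $\Phi \subseteq \Lip(X)$ such that, whenever $a \in K_i$, $b \in K_j$ and $i \neq j$, some $\varphi \in \Phi$ satisfies $|\varphi(a) - \varphi(b)| > \varepsilon$. Let
\[
  A_i = \bigcup_{a \in K_i} \{ x \in X : |\varphi(x) - \varphi(a)| < \varepsilon/4 \text{ for all } \varphi \in \Phi \}.
\]
This is the trace on $X$ of an open set containing $K_i$, so $K_i \subseteq \cl{A_i}$. The choice of $\Phi$ gives $d(A_i,A_j) \geq \varepsilon/2$ for $i \neq j$. Define $f_i(x) = \max(0, 1 - 4d(x,A_i)/\varepsilon)$. Then $f_i = 1$ on $\cl{A_i}$, and at each point of $X$ at most one of the $f_i$ is non-zero.
\end{proof}

\begin{lem}\label{l:disjoint}
Under the assumptions of Theorem~\ref{t:measures}, there are $n_0 < n_1 < \cdots$ and $(8/\varepsilon)$-Lipschitz functions $h_k \colon X \to [0,1]$ such that $\lambda_{n_k}(h_k) \geq \varepsilon/2$ for all $k$, and $h_jh_k = 0$ for $j \neq k$.
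\end{lem}

\begin{proof}
We construct infinite sets $\bN = I_0 \supseteq I_1 \supseteq \cdots$, integers $n_k \in I_k$ with $n_k < \min I_{k+1}$, and $(4/\varepsilon)$-Lipschitz functions $f_k \colon X \to [0,1]$ such that
\begin{equation}\label{e:small}
  f_k = 1 \text{ on } K_{n_k}, \qquad \lambda_n(f_k) \leq 2^{-k-3}\varepsilon \text{ for all } n \in I_{k+1}.
\end{equation}
Given $I_k$, take $N \geq 2^{k+3}/\varepsilon$ of its elements and apply Lemma~\ref{l:finite} to the corresponding sets $K_n$. For every $n$, one of the $N$ resulting functions has $\lambda_n$-integral at most $1/N$. The same function works for infinitely many $n \in I_k$, and this gives $f_k$, $n_k$ and $I_{k+1}$.

Now set
\[
  h_k = \max \bigl( 0, \min (2f_k - 1,\ 1 - 2f_0,\ \ldots,\ 1 - 2f_{k-1}) \bigr).
\]
If $j < k$, then $f_j > 1/2$ wherever $h_j > 0$, and $f_j < 1/2$ wherever $h_k > 0$. Hence $h_jh_k = 0$. Moreover $h_k \geq \mathbf{1}_{K_{n_k}} - 2\sum_{j<k} f_j$ on $S(X)$, so \eqref{e:small} yields $\lambda_{n_k}(h_k) \geq \varepsilon - \varepsilon/2$.
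\end{proof}

We also use Rosenthal's lemma (\cite{Ros}; see \cite[Chapter~VII]{Diestel}): \emph{if $(m_k)$ is a uniformly bounded sequence of positive, finitely additive measures defined on all subsets of $\bN$, and $\delta > 0$, then there is an infinite $I \subseteq \bN$ such that $m_k(I \smallsetminus \{k\}) < \delta$ for all $k \in I$.}

\begin{proof}[Proof of Theorem~\ref{t:measures}]
Let $n_k$ and $h_k$ be given by Lemma~\ref{l:disjoint}. For $A \subseteq \bN$, define $h_A = \sup_{k \in A} h_k$ on $X$, with $h_\varnothing = 0$. This function is $(8/\varepsilon)$-Lipschitz, so it extends continuously to $S(X)$. If $A$ and $A'$ are disjoint, then $h_{A \cup A'} = h_A + h_{A'}$ on $X$, and therefore on $S(X)$. Thus
\[
  m_k(A) = \lambda_{n_k}(h_A)
\]
defines a finitely additive measure of mass at most $1$, and $m_k(\{k\}) \geq \varepsilon/2$. Let $I$ be given by Rosenthal's lemma for $\delta = \varepsilon/4$. For $A \subseteq I$ and $k \in I$, we then have
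\begin{equation}\label{e:split}
  \lambda_{n_k}(h_A) \geq \varepsilon/2 \ \text{ if } k \in A, \qquad
  \lambda_{n_k}(h_A) \leq \varepsilon/4 \ \text{ if } k \notin A.
\end{equation}
The map $\mathcal{U} \mapsto \lim_{k \to \mathcal{U}} \lambda_{n_k}$ is continuous on $\beta I$, and it is injective by \eqref{e:split}. It therefore embeds $\beta I \smallsetminus I$, which contains a copy of $\beta\bN$, in the set of cluster points of $(\lambda_n)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs of the main theorems}\label{s:proof}

From now on, $G$ is a Polish group and $d \leq 1$ is a compatible, right-invariant metric on $G$. We write $V_\varepsilon = \{ g : d(g,1_G) < \varepsilon \}$. Left translation makes $S(G)$ a flow, and
\begin{equation}\label{e:orbit}
  \partial(ga,ha) \leq d(g,h) \qquad \text{for all } g, h \in G,\ a \in S(G).
\end{equation}
Indeed, equality holds for $a \in G$, and $\partial$ is lower semicontinuous.

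Fix a minimal subflow $M \subseteq S(G)$. It is isomorphic to $M(G)$, and there is a continuous, equivariant retraction $r \colon S(G) \to M$ (see \cite[Section~3]{BMT}). We write $Z$ for $Z(G) \subseteq M$. For $\delta > 0$, let $Z_\delta$ be the union of all open subsets of $M$ of diameter at most $\delta$.

The next lemma and proposition do not involve measures. They are essentially contained in \cite{BMT} and in Zucker's study of compatibility points~\cite{Z21}, and we prove them in the form that we need.

\begin{lem}\label{l:open}
Let $W, W_1, W_2$ be non-empty, open subsets of $M$ and let $\delta > 0$.
\begin{enumerate}
\item\label{i:thick} The set $\{ x \in M : \partial(x,\cl{W}) < \delta \}$ is contained in an open subset of $M$ of diameter at most $\diam W + 2\delta$.
\item\label{i:move} If $\partial(W_1,W_2) < \delta$, then $V_\delta W_1$ meets $W_2$.
\end{enumerate}
\end{lem}

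\begin{proof}
\ref{i:thick} The set $A = r^{-1}(W) \cap G$ is dense in $r^{-1}(W)$, which contains $W$. Hence the function $\varphi = d(\cdot,A) \in \Lip(G)$ vanishes on $\cl{W}$, and the open set $W' = \{ x \in M : \varphi(x) < \delta \}$ contains the set in the statement. It suffices to show that every $x \in W'$ is within distance $\delta$ of a point of $\cl{W}$. Take nets $g_i \in G$ and $h_i \in A$ with $g_i \to x$ and $d(g_i,h_i) < \delta$. Then $g_i r(1_G) = r(g_i) \to x$. Along a subnet, $h_i r(1_G) = r(h_i)$ converges to some $y \in \cl{W}$. By \eqref{e:orbit} and lower semicontinuity, $\partial(x,y) \leq \delta$.

\ref{i:move} By Fact~\ref{f:BMT}\ref{i:open}, applied to the open sets $r^{-1}(W_j) \supseteq W_j$, there are $g_1, g_2 \in G$ with $r(g_j) \in W_j$ and $d(g_1,g_2) < \delta$. The element $g_2g_1^{-1} \in V_\delta$ sends $r(g_1)$ to $r(g_2)$.
\end{proof}

We recall Rosendal's criterion (see \cite[Section~3]{BMT}). A continuous, topologically transitive action of $G$ on a Polish space has a comeagre orbit provided that, for every $\delta > 0$, each non-empty open set contains a non-empty open set $U'$ with the following property: $V_\delta W_1$ meets $W_2$ for all non-empty, open $W_1, W_2 \subseteq U'$.

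\begin{prp}\label{p:Z}
We have $Z = \bigcap_{\delta > 0} Z_\delta$. Thus $Z$ is an invariant $G_\delta$ subset of $M$ on which $\partial$ is a compatible metric. If $Z \neq \varnothing$, then $Z$ is dense and Polish, and one of its orbits is comeagre in $M$.
\end{prp}

\begin{proof}
If $x$ belongs to every $Z_\delta$, then $\{x\}$ is a $G_\delta$ subset of the compact space $M$, so $x \in Z$. Conversely, suppose that $x \in Z \smallsetminus Z_\delta$. Then every neighbourhood of $x$ contains a point at distance $> \delta/2$ from $x$. Some sequence of such points converges to $x$, contrary to Fact~\ref{f:BMT}\ref{i:seq}. This proves the equality, from which the compatibility of $\partial$ follows. Invariance is clear from the definition of $Z$.

Assume that $Z \neq \varnothing$. Any orbit in $Z$ is separable and dense in $M$, so $Z$ is dense and separable, and the action on $Z$ is topologically transitive. By Lemma~\ref{l:open}\ref{i:thick}, a point of $M$ at distance $< \delta$ from $Z$ belongs to $Z_{3\delta}$. Hence $Z$ is $\partial$-closed, therefore $\partial$-complete, and so it is Polish.

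Finally, fix $\delta > 0$. Every non-empty open subset of $Z$ contains a non-empty, relatively open set $U'$ of diameter $< \delta$. Let $W_1, W_2$ be open in $M$ with $\varnothing \neq W_j \cap Z \subseteq U'$. By Lemma~\ref{l:open}\ref{i:move}, the open set $vW_1 \cap W_2$ is non-empty for some $v \in V_\delta$. Since $Z$ is dense and invariant, $v(W_1 \cap Z)$ meets $W_2 \cap Z$. Rosendal's criterion gives an orbit comeagre in $Z$, and $Z$ is a dense $G_\delta$ in $M$.
\end{proof}

We now bring in amenability. The following version of Day's condition is due to Schneider and Thom~\cite{ST}. It matters here that one obtains a sequence and not merely a net.

\begin{lem}\label{l:day}
Suppose that $G$ is amenable and let $D \subseteq G$ be countable. There are finitely supported probability measures $\nu_k$ on $G$ such that, for all $g \in D$,
\[
  \lim_{k \to \infty} \ \sup_{f \in \Lip(G)} \Bigl| \int \bigl( f(gh) - f(h) \bigr) \, d\nu_k(h) \Bigr| = 0.
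\]
\end{lem}

\begin{proof}
Let $E \subseteq D$ be finite. For a finitely supported probability measure $\nu$ on $G$ and $\bar f = (f_g) \in \Lip(G)^E$, put
\[
  \Psi(\nu,\bar f) = \sum_{g \in E} \int \bigl( f_g(gh) - f_g(h) \bigr) \, d\nu(h).
\]
The continuous function $a \mapsto \sum_{g \in E} (f_g(ga) - f_g(a))$ on $S(G)$ has integral $0$ for any invariant measure, so its infimum on the dense set $G$ is at most $0$. Thus $\inf_\nu \Psi(\nu,\bar f) \leq 0$ for each $\bar f$. The set $\Lip(G)^E$ is convex and compact for pointwise convergence, and $\Psi$ is affine in each variable and continuous in $\bar f$. The minimax theorem~\cite{Fan} therefore gives $\inf_\nu \max_{\bar f} \Psi(\nu,\bar f) \leq 0$. As $\Lip(G)$ is stable under $f \mapsto 1 - f$, this maximum is the sum over $g \in E$ of the suprema in the statement. It remains to let $E$ exhaust $D$.
\end{proof}

When $G$ is amenable, we fix such a sequence $(\nu_k)$ for a countable dense set $D$. For $x \in M$, let
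\[
  \nu_k * x = \sum_{g \in G} \nu_k(\{g\}) \, \delta_{gx}
\]
be the corresponding average along the orbit of $x$. These averages have the following property:
\begin{equation}\label{e:cluster}
  \text{if $k_n \to \infty$ and $x_n \in M$, every cluster point of $(\nu_{k_n} * x_n)$ is in $\Inv(G)$.}
\end{equation}
Indeed, if $f \in \Lip(G)$, then $h \mapsto f(hx_n)$ belongs to $\Lip(G)$ by \eqref{e:orbit}. So a cluster point $\mu$, which is a measure on $M$, satisfies $(g\mu)(f) = \mu(f)$ for all $g \in D$ and $f \in \Lip(G)$. It is therefore invariant under $D$, and by continuity under $G$.

The central step of the argument is that one finite set approximates all the late averages, whatever their starting point.

\begin{prp}\label{p:tight}
Suppose that $G$ is amenable and that $\Inv(G)$ contains no copy of $\beta\bN$. For every $\varepsilon > 0$, there are a finite set $F \subseteq M$ and an integer $\ell$ such that
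\[
  (\nu_k * x)\bigl( B(F,\varepsilon) \bigr) \geq 1 - \varepsilon \qquad \text{for all } k \geq \ell \text{ and all } x \in M.
\]
\end{prp}

\begin{proof}
Suppose that this fails for some $\varepsilon$. We choose $k_0 < k_1 < \cdots$, points $x_n \in M$ and finite sets $K_n \subseteq M$ recursively. Let $F_n = \bigcup_{m<n} K_m$. By assumption, there are $k_n$, larger than the integers chosen so far, and $x_n \in M$ such that $\lambda_n = \nu_{k_n} * x_n$ gives mass $> \varepsilon$ to the complement of $B(F_n,\varepsilon)$. Put $K_n = \supp \lambda_n \smallsetminus B(F_n,\varepsilon)$.

The measures $\lambda_n$ and the sets $K_n$ satisfy the hypotheses of Theorem~\ref{t:measures}. By \eqref{e:cluster}, we get a copy of $\beta\bN$ in $\Inv(G)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The implication \ref{i:metr} $\Rightarrow$ \ref{i:beta} is clear. Since $\Inv(G) \neq \varnothing$, condition \ref{i:conull} implies that $Z \neq \varnothing$, so the last assertion of the theorem follows from \ref{i:conull} and Proposition~\ref{p:Z}.

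\ref{i:beta} $\Rightarrow$ \ref{i:conull}. Let $\mu \in \Inv(G)$ and $\varepsilon > 0$. Take $F$ and $\ell$ as in Proposition~\ref{p:tight}, and write $\nu = \nu_\ell$. For $y \in F$, let $B_y = M \cap B(\{y\},\varepsilon)$ and let $W_y$ be the interior of $B_y$ in $M$. Set
\[
  C = \bigcup_{y \in F} \cl{W_y}, \qquad N = \bigcup_{y \in F} (B_y \smallsetminus W_y).
\]
Each $B_y$ is closed, so $N$ is nowhere dense in $M$. The same is true of the finite union $N' = \bigcup_{g \in \supp \nu} g^{-1}N$. If $x \in M \smallsetminus N'$, then $(\nu * x)(N) = 0$, and hence
\begin{equation}\label{e:C}
  \sum_{g} \nu(\{g\}) \, \mathbf{1}_C(gx) = (\nu * x)(C) \geq 1 - \varepsilon.
\end{equation}
As $C$ is closed, the left-hand side is an upper semicontinuous function of $x$. Therefore \eqref{e:C} holds for all $x \in M$. Integrating it against the invariant measure $\mu$, we obtain $\mu(C) \geq 1 - \varepsilon$.

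Each non-empty $W_y$ has diameter at most $2\varepsilon$, so $C \subseteq Z_{4\varepsilon}$ by Lemma~\ref{l:open}\ref{i:thick}. Thus $\mu(Z_\delta) \geq 1 - \varepsilon$ whenever $4\varepsilon \leq \delta$. It follows that $\mu(Z_\delta) = 1$ for all $\delta > 0$, and so $Z = \bigcap_{n \geq 1} Z_{1/n}$ has measure $1$.

\ref{i:conull} $\Rightarrow$ \ref{i:metr}. Since $Z$ is second countable, countably many continuous functions on $M$ separate its points. They define a continuous map $\pi \colon M \to [0,1]^{\bN}$ that is injective on $Z$. For $\mu \in \Inv(G)$ and compact $K \subseteq Z$, we have $Z \cap \pi^{-1}(\pi(K)) = K$, and hence $\mu(K) = (\pi_*\mu)(\pi(K))$. By inner regularity, $\mu$ is determined by $\pi_*\mu$. So $\pi_*$ embeds the compact space $\Inv(G)$ in the metrizable space of probability measures on $[0,1]^{\bN}$.
\end{proof}

The first assertion of Theorem~\ref{t:generic} is the case where $\Inv(G)$ is a point. The second follows from it and from a theorem of Zucker~\cite{Z21}: if $G$ is Polish and $H$ is the stabilizer of a point of $M(G)$ with comeagre orbit, then $H$ is extremely amenable and $M(G)$ is isomorphic to the Samuel compactification of $G/H$, for the quotient of the right uniformity.

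\begin{proof}[Proof of Theorem~\ref{t:locsin}]
Since $G$ is locally SIN and $d(vg,vh) = d(vgh^{-1}v^{-1},1_G)$, there is $\rho > 0$ with the following property: for each $\varepsilon > 0$, there is $\delta > 0$ such that $d(g,h) < \delta$ implies $d(vg,vh) \leq \varepsilon$ for all $v \in V_\rho$. By Fact~\ref{f:BMT}\ref{i:open}, every pair of points of $S(G)$ at distance $< \delta$ is a limit of such pairs from $G$. Lower semicontinuity then gives
\begin{equation}\label{e:equi}
  \partial(x,y) < \delta \implies \partial(vx,vy) \leq \varepsilon \qquad (x, y \in M,\ v \in V_\rho).
\end{equation}

By Theorem~\ref{t:main}, $Z$ is dense. Choose a non-empty open set $U \subseteq M$ of diameter $< \rho$. We claim that $\cl{U}$ is totally bounded. Given $\varepsilon$, take $\delta$ as in \eqref{e:equi} and a non-empty open $W \subseteq U$ of diameter $< \delta$. Fix $w \in W$ and $\mu \in \Inv(G)$. Finitely many translates of $W$ cover $M$, so $\mu(W) > 0$. Hence a maximal pairwise disjoint family of sets of the form $vW$, with $v \in V_\rho$, is finite, say $v_1W, \ldots, v_nW$. Every $vW$ with $v \in V_\rho$ meets one of them, and all these sets have diameter at most $\varepsilon$. Therefore
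\[
  V_\rho W \subseteq B\bigl( \{v_1w, \ldots, v_nw\}, 2\varepsilon \bigr).
\]
The right-hand side is closed, and the left-hand side meets every non-empty open subset of $U$ by Lemma~\ref{l:open}\ref{i:move}. This proves the claim.

Being also $\partial$-complete, $\cl{U}$ is $\partial$-compact, so the two topologies agree on it. In particular $U \subseteq Z$. By minimality $M = GU \subseteq Z$, and $Z$ is metrizable.
\end{proof}

We turn to applications. The first recovers the theorem on locally compact groups quoted in the introduction, together with a lower bound on the number of measures.

\begin{cor}
If $G$ is an amenable, locally compact, non-compact Polish group, then $M(G)$ carries at least $2^{\fc}$ invariant probability measures.
\end{cor}

\begin{proof}
The group is locally SIN, and $M(G)$ is not metrizable by \cite{KPT}. Apply Theorem~\ref{t:locsin}.
\end{proof}

It was observed in \cite{BMT} that a Polish SIN group with metrizable universal minimal flow is uniquely ergodic. We can now describe the uniquely ergodic SIN groups completely.

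\begin{cor}\label{c:SIN}
For a Polish SIN group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is uniquely ergodic;
\item $0 < |\Inv(G)| < 2^{\fc}$;
\item $M(G)$ is metrizable;
\item $G$ has a closed, normal, extremely amenable subgroup $H$ such that $G/H$ is compact.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (i) implies (ii). Theorem~\ref{t:locsin} gives (ii) $\Rightarrow$ (iii), and (iii) $\Rightarrow$ (iv) is proved in \cite[Section~3]{BMT}. Under (iv), the $H$-fixed points of a minimal flow form a non-empty subflow, so $H$ acts trivially on it. Every minimal flow is thus a homogeneous space of the compact group $G/H$, and has exactly one invariant probability measure.
\end{proof}

For instance, if an abelian Polish group has no non-trivial continuous character, then either it is extremely amenable or its universal minimal flow carries at least $2^{\fc}$ invariant measures.

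Unique ergodicity of a flow gives uniform convergence of the averages of each continuous function, at a rate that depends on the function. For a uniquely ergodic group, there is one rate for all minimal flows and all functions that are $1$-Lipschitz along orbits.

\begin{cor}\label{c:uniform}
Let $G$ be a uniquely ergodic Polish group. There is a sequence $c_k \to 0$ with the following property. Let $Y$ be a minimal flow with invariant measure $\mu_Y$, and let $f \colon Y \to [0,1]$ be continuous and satisfy $|f(gy) - f(y)| \leq d(g,1_G)$ for all $g \in G$, $y \in Y$. Then
\[
  \Bigl| \int f(gy) \, d\nu_k(g) - \mu_Y(f) \Bigr| \leq c_k \qquad \text{for all } y \in Y \text{ and all } k.
\]
\end{cor}

\begin{proof}
Let $\mu$ be the invariant measure on $M$, and put
\[
  c_k = \sup \{ |(\nu_k * x)(f) - \mu(f)| : x \in M,\ f \in \Lip(G) \}.
\]
If $\pi \colon M \to Y$ is a factor map and $f$ is as in the statement, then $f \circ \pi \circ r$ restricts to an element of $\Lip(G)$ and agrees with $f \circ \pi$ on $M$. So it is enough to prove that $c_k \to 0$.

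Otherwise, there are $c > 0$, measures $\lambda_n = \nu_{k_n} * x_n$ with $k_n \to \infty$, and $f_n \in \Lip(G)$ such that $|(\lambda_n - \mu)(f_n)| \geq c$. By \eqref{e:cluster}, $\lambda_n \to \mu$. Fix $0 < \varepsilon < c/8$ and take $F$ as in Proposition~\ref{p:tight}. The closed set $B(F,\varepsilon)$ has measure at least $1 - \varepsilon$ for all but finitely many $\lambda_n$, and therefore also for $\mu$. After passing to a subsequence, we may assume that $|f_n - f_0| \leq \varepsilon$ on $F$ for all $n$. Then $|f_n - f_0| \leq 3\varepsilon$ on $B(F,\varepsilon)$, so $|(\lambda_n - \mu)(f_n - f_0)| \leq 8\varepsilon$ for large $n$. Since $(\lambda_n - \mu)(f_0) \to 0$, we get $c \leq 8\varepsilon$, a contradiction.
\end{proof}

\begin{rmk}
The argument also applies without amenability. Let $G$ be any Polish group, let $m$ be a countably supported probability measure on $G$, and take $\nu_k = \frac{1}{k}\sum_{j=1}^k m^{*j}$. Then \eqref{e:cluster} holds with $\Inv(G)$ replaced by the set of $m$-stationary measures on $M$, and every stationary measure $\mu$ satisfies $\nu_k * \mu = \mu$. The proof of \ref{i:beta} $\Rightarrow$ \ref{i:conull} goes through with two changes. In Proposition~\ref{p:tight}, one takes for $K_n$ a finite set of mass $> \varepsilon$ outside $B(F_n,\varepsilon)$. The set $N'$ is now meagre, so its complement is still dense. Hence, if $G$ does not have the generic point property, there are at least $2^{\fc}$ stationary measures on $M(G)$ for every such $m$.
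\end{rmk}

\begin{thebibliography}{99}

\bibitem{AKL} O.~Angel, A.~S. Kechris, and R.~Lyons, \emph{Random orderings and unique ergodicity of automorphism groups}, J. Eur. Math. Soc. \textbf{16} (2014), 2059--2095.

\bibitem{BY} I.~Ben~Yaacov, \emph{Lipschitz functions on topometric spaces}, J. Log. Anal. \textbf{5} (2013).

\bibitem{BMT} I.~Ben~Yaacov, J.~Melleray, and T.~Tsankov, \emph{Metrizable universal minimal flows of Polish groups have a comeagre orbit}, Geom. Funct. Anal. \textbf{27} (2017), 67--77.

\bibitem{Chou} C.~Chou, \emph{On the size of the set of left invariant means on a semigroup}, Proc. Amer. Math. Soc. \textbf{23} (1969), 199--205.

\bibitem{Diestel} J.~Diestel, \emph{Sequences and series in Banach spaces}, Graduate Texts in Mathematics, vol.~92, Springer, 1984.

\bibitem{Fan} K.~Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. \textbf{39} (1953), 42--47.

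\bibitem{GW} E.~Glasner and B.~Weiss, \emph{Minimal actions of the group $\mathbb{S}(\mathbb{Z})$ of permutations of the integers}, Geom. Funct. Anal. \textbf{12} (2002), 964--988.

\bibitem{Gro} A.~Grothendieck, \emph{Sur les applications lin\'eaires faiblement compactes d'espaces du type $C(K)$}, Canad. J. Math. \textbf{5} (1953), 129--173.

\bibitem{Jahel} C.~Jahel, \emph{Some progress on the unique ergodicity problem}, Ph.D. thesis, Universit\'e Claude Bernard Lyon~1, 2021.

\bibitem{JZ} C.~Jahel and A.~Zucker, \emph{Topological dynamics of Polish group extensions}, arXiv preprint, 2019.

\bibitem{KPT} A.~S. Kechris, V.~G. Pestov, and S.~Todorcevic, \emph{Fra\"{\i}ss\'e limits, Ramsey theory, and topological dynamics of automorphism groups}, Geom. Funct. Anal. \textbf{15} (2005), 106--189.

\bibitem{Kw} A.~Kwiatkowska, \emph{Universal minimal flows of generalized Wa\.{z}ewski dendrites}, J. Symb. Log. \textbf{83} (2018), 1618--1632.

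\bibitem{Lotz} H.~P. Lotz, \emph{Uniform convergence of operators on $L^\infty$ and similar spaces}, Math. Z. \textbf{190} (1985), 207--220.

\bibitem{Mel} J.~Melleray, \emph{Some aspects of topological dynamics of Polish groups (with an introduction to descriptive set theory)}, arXiv:2602.23799.

\bibitem{Pachl} J.~Pachl, \emph{Uniform spaces and measures}, Fields Institute Monographs, vol.~30, Springer, 2013.

\bibitem{Ros} H.~P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. \textbf{37} (1970), 13--36.

\bibitem{ST} F.~M. Schneider and A.~Thom, \emph{On F{\o}lner sets in topological groups}, Compos. Math. \textbf{154} (2018), 1333--1361.

\bibitem{Weiss} B.~Weiss, \emph{Minimal models for free actions}, Dynamical systems and group actions, Contemp. Math., vol.~567, Amer. Math. Soc., 2012, 249--264.

\bibitem{Z14} A.~Zucker, \emph{Amenability and unique ergodicity of automorphism groups of Fra\"{\i}ss\'e structures}, Fund. Math. \textbf{226} (2014), 41--61.

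\bibitem{Z16} A.~Zucker, \emph{Topological dynamics of automorphism groups, ultrafilter combinatorics, and the generic point problem}, Trans. Amer. Math. Soc. \textbf{368} (2016), 6715--6740.

\bibitem{Z21} A.~Zucker, \emph{Maximally highly proximal flows}, Ergodic Theory Dynam. Systems \textbf{41} (2021), 2220--2240.

\end{thebibliography}

\end{document}
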